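\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amssymb,stmaryrd,mathrsfs}
\usepackage{hyperref}

\newcommand\Cx{\mathbb{C}}
\newcommand\bA{\mathbb{A}}
\newcommand\bL{\mathbb{L}}
\newcommand\sO{\mathscr{O}}
\newcommand\sP{\mathscr{P}}
\newcommand\sG{\mathscr{G}}
\newcommand\cA{\mathcal{A}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\renewcommand\H{\mathrm{H}}
\newcommand\DR{\mathrm{DR}}
\newcommand\Symm{\mathrm{Symm}}
\newcommand\per{\mathrm{per}}
\newcommand\ev{\mathrm{ev}}
\newcommand\gr{\mathrm{gr}}
\newcommand\vir{\mathrm{vir}}
\newcommand\Pf{\mathrm{Pf}}
\newcommand\ten{\otimes}
\newcommand\pd{\partial}
\newcommand\eps{\epsilon}
\newcommand\half{\tfrac{1}{2}}
\newcommand\brh{\llbracket\hbar\rrbracket}
\newcommand\lah{(\!(\hbar)\!)}
\newcommand\co{\colon\thinspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
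\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{properties}[theorem]{Properties}

\begin{document}

\begin{abstract}
We show that a quasi-projective $(-2)$-shifted symplectic derived scheme admits a solution of the quantum master equation precisely when it is orientable, and that each orientation has a canonical such quantisation. In virtual dimension $v$, the Borel--Moore class of this quantisation is $\hbar^{v/2}$ times the Oh--Thomas virtual class, with no higher corrections. Donaldson--Thomas invariants of Calabi--Yau fourfolds are thus the correlation functions of a Batalin--Vilkovisky integral. This was previously known only for schemes with a global strict model, and only up to an undetermined power series.
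\end{abstract}

\title[Quantisation and virtual classes]{Deformation quantisation and virtual fundamental classes for $(-2)$-shifted symplectic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Quantising an $n$-shifted symplectic structure \cite{PTVV} should give a category when $n=0$, a complex when $n=-1$, and an element of a complex when $n=-2$. The last two shifts occur on moduli of sheaves on Calabi--Yau threefolds and fourfolds, and the main reason to quantise them is the expectation that the outcome is Donaldson--Thomas theory. For $n=-1$, Pridham \cite{Pri2} constructed canonical quantisations and related them to vanishing cycles (see also \cite{Pri4}). For $n=-2$, the last section of \cite{Pri2} proposes that a quantisation is a solution $e^S$ of a quantum master equation. Such a solution has a class in Borel--Moore homology, which is to be compared with the virtual class of Borisov and Joyce \cite{BJ}.

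This proposal is developed in \cite{Pri3}. Quantisations are parametrised there, and are shown to exist when the structure sheaf has a flat right connection. For a dg manifold of virtual dimension $v$ with a \emph{strict} symplectic structure, their classes are shown to lie in $\hbar^{v/2}[X]_{BJ}\cdot(1+\hbar^2\Cx\brh)$. Strictness means in effect that $X$ is cut out globally by an isotropic section of an orthogonal bundle. Moduli spaces come with such presentations only locally \cite{BBJ}, and a Borel--Moore class is not determined locally, so this leaves the comparison open in the cases which motivated it.

In this paper we prove the comparison for all quasi-projective derived schemes, and we remove the undetermined power series. We use the algebraic virtual class of Oh and Thomas \cite{OT1}. On projective moduli spaces of sheaves on Calabi--Yau fourfolds, it agrees with the Borisov--Joyce class after inverting $2$ \cite{OT2}. The following is Theorem \ref{mainthm}, in which $\per$ is the period map to Borel--Moore homology.

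\begin{theorem*}
Let $X$ be a quasi-projective $(-2)$-shifted symplectic derived scheme over $\Cx$, of virtual dimension $v$ and with underlying scheme $Z$.
\begin{enumerate}
\item $X$ admits a quantisation if and only if it is orientable.
\item Each orientation $o$ lifts to a homogeneous quantisation $\Psi_o$, unique up to homotopy. Every quantisation is homotopic to $u\Psi_o$ for a unique unit $u\in \H^0(Z,\Cx)\brh$.
\item For all $\gamma\in\H^*(Z,\Cx)$, we have
\[
\per(\gamma\Psi_o)=\zeta\,\hbar^{v/2}\,\gamma\cap[X]^{\vir}_o ,
\]
where the right-hand side is zero for odd $v$.
\end{enumerate}
\end{theorem*}

Here $\zeta$ is a fourth root of unity coming from sign conventions, the same on all components of $Z$. Homogeneity means that $\Psi_o$ is an eigenvector of $\hbar\pd_\hbar$ up to homotopy. Neither $\Psi_o$ nor $\per$ involves a Darboux chart, a normal cone or a real cut.

The proof rests on two observations. The first is that integral forms on $X$ are the local cohomology of the de Rham algebra, so that the period map is induced by a ring homomorphism (\S\ref{quantsn}). The second is that a quantisation lies in a complex of formal Gaussians, which depends only on its covariance (\S\ref{gausssn}). Unlike symplectic structures and their quantisations, Gaussians can be pulled back along smooth maps. We can therefore pass to an affine Jouanolou cover of $X$, where the covariance becomes invertible after stabilisation and a homotopy. The Gaussian complex is then free of rank one over a completed de Rham algebra, and it is generated by an algebraic version of the Mathai--Quillen form \cite{MQ}. In \S\ref{eulersn} we identify the period of that form with the localised square root Euler class, and in \S\ref{canonsn} we deduce the theorem.

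The use of the $\hbar$-derivative to kill higher obstructions and to select a quantisation comes from \cite{Pri2}, and the appearance of Euler classes for strict models was found in \cite{Pri3}. The blow-up argument in \S\ref{eulersn} follows Kiem and Park \cite{KP}. We do not treat stacks, and since our coefficients are complex we say nothing about torsion in the virtual class.

\subsection*{Notation}
We work over $\Cx$, with cohomological gradings and graded commutators. The symbols $\pm$ and $\zeta$ denote a sign and a fourth root of unity which depend only on the degrees and ranks of the objects involved. Their values may change from line to line.

For $Z$ closed in a smooth variety $V$ of dimension $n$, we identify $\H^{BM}_k(Z,\Cx)$ with $\H^{2n-k}_Z(V,\Omega_V^\bullet)$ as in \cite{Har}. Cycle classes are normalised so that $0\in\bA^1$ has class $dx/x$.

\tableofcontents

\section{Quantisations on dg manifolds}\label{quantsn}

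In this section we give a linear formulation of the quantum master equation, and define the periods of its solutions.

\subsection{Integral forms and periods}

\begin{definition}
A dg manifold $X$ consists of a smooth quasi-projective variety $V$ of pure dimension $n$ and a sheaf $(\sO_X,\delta)$ of commutative dg algebras (CDGAs) with $\sO_X^0=\sO_V$. On each affine open, we require $\sO_X$ to be the free graded-commutative algebra on a sum of vector bundles, one in each negative degree.

We write $\sO_X^{-1}=E^*$, with $E$ of rank $r$. The map $\delta\co E^*\to\sO_V$ is a section $s$ of $E$, with ideal $I$ and zero scheme $Z$. We write $Y$ for the dg manifold given by the Koszul algebra $\Lambda E^*\subset\sO_X$.
\end{definition}

By a quasi-projective derived scheme we mean a finitely presented derived scheme with a closed immersion into a smooth quasi-projective variety. It is modelled by a dg manifold, obtained by adjoining vector bundles of generators as in \cite[\S2.7]{CK}.

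Let $\Omega_X=\bigoplus_p\Omega^p_X$ be the algebra of forms. We grade it by total degree and give it the differential $D=d+\delta$. We call $p$ the form degree. Locally we write $x$ for co-ordinates on $V$, and $y,z$ for the generators of degrees $-1,-2$. Thus $dx,dy,dz$ have degrees $1,0,-1$, and $Dy=dy+s$. The only generators of $\Omega_X$ of positive degree are the $n$ odd elements $dx$, so
\begin{equation}\label{finite}
\text{in each degree, $\Omega_X$ is locally a finite free $\sO_V[dy]$-module.}
\end{equation}
The degree $0$ subalgebra is $\sO_V[dy]$ modulo nilpotents. Hence $\Omega_X$ localises to a sheaf of CDGAs $\tilde\Omega_X$ on the total space of $E$.

\begin{definition}
The complex $(\Sigma_X,D)$ of integral forms is the $r$th local cohomology sheaf of $\tilde\Omega_X$ along the zero section $V\subset E$, taken in each degree. Locally,
\[
\Sigma_X=\Omega_X\big[(dy^1\cdots dy^r)^{-1}\big]\Big/\sum_a\Omega_X\big[(\textstyle\prod_{b\neq a}dy^b)^{-1}\big].
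\]
We write $\Sigma_X^{(p)}$ for the part of form degree $p\in\mathbb{Z}$.
\end{definition}

By \eqref{finite}, the form degree on $\Sigma_X$ is bounded above in each total degree, and the other local cohomology sheaves vanish.

The graded algebra map $\sO_X\to\sO_V$ extends uniquely to a CDGA map
\[
\eps\co(\Omega_X,D)\to(\Omega_V,d),\qquad \eps(da)=d\,\eps(a)-\eps(\delta a).
\]
It sends $dy$ to $-s$. It therefore localises to a map $(-s)^{-1}\tilde\Omega_X\to\Omega_V$ along the section $-s\co V\to E$, and this section meets the zero section in $Z$.

\begin{definition}
The period map is
\[
\per\co\H^k(V,\Sigma_X)\cong\H^{k+r}_V(E,\tilde\Omega_X)\xrightarrow{\ \eps\ }\H^{k+r}_Z(V,\Omega_V)=\H^{BM}_{2n-k-r}(Z,\Cx).
\]
We apply it to Laurent series in $\hbar$ coefficient by coefficient.
\end{definition}

\begin{properties}\label{perprops}
Since $\per$ is a pullback in cohomology with supports, it has the following properties.
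\begin{enumerate}
\item It commutes with the map $\Sigma_Y\to\Sigma_X$, and with pullback along any morphism $W\to V$ of smooth varieties.
\item It takes products of integral forms on a fibre product $X_1\times_VX_2$ to cup products, up to sign.
\item Via $\eps$, it is linear over the cohomology of the Hodge completion $\prod_p\Omega^p_X$.
\end{enumerate}
\end{properties}

\begin{example}\label{basicex}
If $V=\bA^r$ and $\delta y^a=x^a$, then $\tau:=\prod_a dx^a/dy^a$ is closed. Its period $\pm\prod_a dx^a/x^a$ is the class of the origin, up to sign.

If instead $s=0$, then $\kappa:=\prod_a y^a/dy^a$ is closed and independent of the frame, and $\per(\kappa)=\pm1\in\H^0(V,\Omega_V)$. To see the last claim, we may work locally and assume $r=1$. Then $\kappa$ lifts to a cocycle $(\pm1,y/dy)$ in the \v Cech complex $\Omega_Y\to\Omega_Y[(dy)^{-1}]$, which $\eps$ sends to $\pm1$.
\end{example}

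\subsection{Poisson structures and their quantisations}

Fix a finite affine open cover $\{U_a\}$ of $V$. For a complex of sheaves $\mathscr F$, let $C(\mathscr F)$ be the Thom--Whitney complex. Its elements are families $f_J\in\Gamma(U_J,\mathscr F)\ten\Omega^\bullet(\Delta^J)$, indexed by non-empty sets $J$ of indices and compatible under restriction to faces. We write $t$ for co-ordinates on the simplices $\Delta^J$, and we absorb their de Rham differential into $\delta$.

The functor $C$ respects products, and integration over simplices is a quasi-isomorphism to the \v Cech complex. By induction on skeleta, a map defined by multiplication with cocycles is a quasi-isomorphism if its components at the vertices are quasi-isomorphisms of quasi-coherent complexes. We set
\[
\DR(X):=\Big(\prod_pC(\Omega^p_X),D\Big),
\]
with its Hodge filtration $F^\bullet$.

Let $\sP^j:=\mathscr{H}\!om_{\sO_X}(\Omega^j_X,\sO_X)$ be the sheaf of $(-2)$-shifted $j$-vectors. A $j$-vector $\xi$ acts on $\Omega_X$ by a contraction $\iota_\xi$, which lowers form degree by $j$. This is a differential operator, so it also acts on $\Sigma_X$. Contractions commute with one another, and we fix the sign of the Schouten bracket by $[[d,\iota_\xi],\iota_\eta]=\iota_{[\xi,\eta]}$.

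From now on, assume that $\bL_X=\Omega^1_X$ is perfect of amplitude $[-2,0]$ and rank $v$. The tangent complex restricted to $Z$ then has a truncation
\begin{equation}\label{tangent}
T_V|_Z\to E|_Z\to F,
\end{equation}
with $F$ a vector bundle of rank $m=v-n+r$. Locally, the truncation has a contractible complement. Put $e:=n-m$.

\begin{definition}
A volume form is a $\delta$-cocycle $\nu\in C(\Sigma_X^{(v)})$ of degree $e$ which generates the cohomology of the fibre of $\Sigma_X^{(v)}$ at every closed point of $Z$.
\end{definition}

\begin{lemma}\label{berlemma}
The complex $(\Sigma_X^{(p)},\delta)$ is acyclic for $p>v$, and $\Sigma^{(v)}_X\simeq\det\bL_X[-e]$. For a volume form $\nu$, the maps $C(\sP^j)\to C(\Sigma_X^{(v-j)})[e]$ given by $\xi\mapsto\iota_\xi\nu$ are quasi-isomorphisms.
\end{lemma}
\begin{proof}
Filter $\Sigma_X$ by the number of differentials of generators of degree $\le-2$. This filtration is increasing and exhaustive, with graded pieces $\Sigma_Y\ten_{\sO_Y}\Omega^j_{X/Y}$. Since $\Omega^1_{X/Y}|_Z$ is a shift of $F^*$, the module $\Omega^j_{X/Y}$ is acyclic for $j>m$ and is $\det\bL_{X/Y}[m]$ for $j=m$. The highest form degree in $\Sigma_Y$ is $n-r$, and
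\[
\Sigma_Y^{(n-r)}=\sO_Y\ten\Omega^n_V\ten\det E=\det\bL_Y[-n].
\]
This gives the first two statements.

The last statement concerns $\sO_X$-modules whose cohomology is coherent and bounded above, so it can be checked on derived fibres at points of $Z$. There the contractible complement of \eqref{tangent} contributes to neither side. For the complex \eqref{tangent} itself the map is an isomorphism, because integral forms are freely generated under contractions by $\prod dx\prod dz/\prod dy$.
\end{proof}

\begin{definition}
A $(-2)$-shifted Poisson structure is a sequence of elements $\pi_j\in C(\sP^j)$ of degree $0$, for $j\ge2$, whose sum $\pi$ satisfies $\delta\pi+\half[\pi,\pi]=0$. It is non-degenerate if $\pi_2^\sharp\co\Omega^1_X\to\sP^1$ is a quasi-isomorphism on each $U_a$.
\end{definition}

By \cite{Pri1,CPTVV}, together with descent for Maurer--Cartan spaces \cite{Hin}, every $(-2)$-shifted symplectic structure on $X$ corresponds to a non-degenerate $\pi$, with $\pi_2^\sharp$ inverse to the symplectic form. \emph{We now fix such a $\pi$.}

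The form trivialises $(\det\bL_X)^{\ten2}$. An orientation is a trivialisation $o$ of $\det\bL_X|_Z$ whose square is this trivialisation. Orientations are the sections of a $\mu_2$-torsor, so each of them extends from $Z$ to $X$, and by Lemma \ref{berlemma} it is the restriction of a volume form.

Put $S_\pi:=\sum_j\hbar^{j-1}\pi_j$. The Maurer--Cartan equation gives
\[
e^{-\iota_{S_\pi}}\,D\,e^{\iota_{S_\pi}}=D+[d,\iota_{S_\pi}],
\]
and $[d,\iota_{\pi_j}]$ lowers form degree by $j-1$. Hence the following is a subcomplex of $(C(\Sigma_X)\brh,D)$.

\begin{definition}\label{quantdef}
Write $F_j\Sigma_X:=\bigoplus_{p\ge v-j}\Sigma_X^{(p)}$, and set
\[
\cQ_\pi:=e^{\iota_{S_\pi}}\prod_{j\ge0}\hbar^j\,C(F_j\Sigma_X).
\]
The leading term of an element is its component in $\hbar^0C(\Sigma_X^{(v)})$. A quantisation of $\pi$ is a cocycle $\Psi\in\cQ_\pi$ of degree $e$ whose leading term is a volume form. Two quantisations are homotopic if they are cohomologous in $\cQ_\pi$.
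\end{definition}

Since $2n-e-r=v$, a quantisation has a period $\per(\Psi)\in\H^{BM}_v(Z,\Cx)\brh$.

\begin{remark}
Suppose that $\sO_X$ is generated in degrees $\ge-2$, as can always be arranged locally. Then $\Sigma_X^{(v)}$ is the Berezinian, and $\Sigma_X=\bigoplus_j\sP^j\ten\Sigma^{(v)}_X$ is its right de Rham complex, the complex of integral forms of \cite{BL}. Where the leading term $\nu$ is invertible, we can write $\Psi=e^S\nu$ with $S\in\prod_{j\ge2}\hbar^{j-1}\sP^{\le j}$ lifting $\pi$. The equation $D\Psi=0$ is then the quantum master equation of \cite{Pri3}, for the flat right connection which $\nu$ transports to $\sO_X$.

Thus Definition \ref{quantdef} combines an $E_{-1}$ quantisation with the identification $\sO_X\simeq\det\bL_X$ of right $\mathscr D$-modules used in \cite{Pri3} to obtain a Borel--Moore class. That class is constructed there by way of the dualising complex; we use the explicit map $\per$ throughout.
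\end{remark}

\begin{example}
For $X=T^*[-2]\bA^n$ and $\pi=\sum_i\pd_{x^i}\pd_{z^i}$, we may take $\Psi=e^{\hbar\iota_\pi}\prod_i dx^idz^i$. Since $\eps(dz)=0$, its period is $\pm\hbar^n[\bA^n]$. Here $v=2n$.
\end{example}

\section{Gaussian integral forms}\label{gausssn}

We now embed $\cQ_\pi$ in a larger complex which depends on much less of the Poisson structure. Until \S\ref{twistsn}, $X$ can be any dg manifold.

\subsection{Weights and covariances}

Give $\hbar$ weight $2$, and give an element of form degree $p$ weight $p$.

\begin{definition}
Let $\cA=\cA(X)$ be the completion of $C(\Omega_X)[\hbar^{\pm1}]$ with respect to weight, taken in each total degree. Its elements are sums $\sum_{w\ge w_0}a_w$, where $a_w$ is a Laurent polynomial in $\hbar$ of weight $w$. Let $\hat\Sigma$ be the same completion of $C(\Sigma_X)[\hbar^{\pm1}]$. For $b\in C(\sP^2)$ of degree $0$, define the Gaussian complex
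\[
G_b=G_b(X):=e^{\hbar\iota_b}\,\hat\Sigma\ \subset\ C(\Sigma_X)\lah .
\]
The covariance $\bar b$ is the coefficient of $\pd_{dy^a}\pd_{dy^c}$ in $\iota_b$, modulo terms involving $dt$. It is the family of sections $b(dy^a\,dy^c)$ of $\Symm^2E$ over the simplices.
\end{definition}

The inclusion $\hat\Sigma\subset C(\Sigma_X)\lah$ holds because form degree is bounded above. By contrast, an element of $\cA$ is a series $\sum_{k\in\mathbb{Z}}\hbar^ka_k$ with $a_k\in\DR(X)$ which may be infinite in both directions. The algebra $\cA$ contains $\DR(X)\lah$.

The operator $\hbar\iota_b$ has weight $0$, so $G_b$ has a complete filtration by weight. Note that $\cQ_\pi\subset G_{\pi_2}$, because $\hbar^{j-1}\iota_{\pi_j}$ has weight $j-2$. An element of $\cQ_\pi$ with leading term $\nu$ has weights $\ge v$, and its component of weight $v$ is $e^{\hbar\iota_{\pi_2}}\nu$.

\begin{lemma}\label{gausslemma}
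\begin{enumerate}
\item The subspace $G_b$ depends only on $\bar b$.
\item It is stable under $D$, $\hbar\pd_\hbar$ and multiplication by $\cA$.
\item Let $h\in C(\sP^2)$ have degree $-1$, and let $\beta\in F^1\DR(X)$ be closed of degree $1$. Then
\[
U_h:=\exp[D-\beta,\hbar\iota_h]
\]
commutes with $D-\beta$ and maps $G_b$ to $G_{b+\delta h}$. It equals $e^{\hbar\iota_{\delta h}}$ modulo terms of positive weight, and it is homotopic to the identity on $(C(\Sigma_X)\lah,D-\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\bar b=\bar b'$. In local co-ordinates, each term of $\iota_{b-b'}$ either multiplies by some $dt$, or removes a differential of a generator other than $y$. In a given total degree this can only happen boundedly often. Thus $e^{\hbar\iota_{b-b'}}$ is a polynomial in $\hbar$, and so preserves $\hat\Sigma$.

(2) Iterated commutators with $\iota_b$ eventually kill $d$, $\delta$, $\hbar\pd_\hbar$, any contraction, and multiplication by any $p$-form. Conjugating one of these operators by $e^{\hbar\iota_b}$ therefore gives an operator of the same weight which is polynomial in $\hbar$. Sums of such operators with weights tending to infinity act on $\hat\Sigma$.

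(3) Write $[D-\beta,\hbar\iota_h]=M+N$, where $M=\hbar\iota_{\delta h}$ and $N=\hbar[d-\beta,\iota_h]$. The operator $N$ has weights $\ge1$. Now $e^{-M}e^{M+N}$ is the sum of the iterated integrals of $e^{-\lambda M}Ne^{\lambda M}$ over $\lambda\in[0,1]$. The $k$-fold integral has weights $\ge k$ and is built from the operators in (2), so the sum preserves $G_b$. Finally, $U_h-1$ is the commutator of $D-\beta$ with $\hbar\iota_h\sum_{k\ge1}(M+N)^{k-1}/k!$, which converges $\hbar$-adically.
\end{proof}

\subsection{The completed de Rham algebra}

For a closed point $x\in Z\cap U_a$, define $\ev_x\co\cA\to\Cx\lah$ by taking the component on $U_a$, discarding forms of positive form degree and evaluating at $x$. This map kills the image of $D-\beta$ for every $\beta\in F^1\DR(X)$.

\begin{lemma}\label{drlemma}
The map $\eps$ gives an isomorphism $\H^*\DR(X)\cong\H^*(Z,\Cx)$, and the maps $\ev_x$ give an isomorphism $\H^0\cA\cong\H^0(Z,\Cx)\lah$.
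\end{lemma}
\begin{proof}
Integration over simplices is a quasi-isomorphism in each weight. Thus $\DR(X)$ and $\cA$ are quasi-isomorphic to the \v Cech complexes of the corresponding completions of $\Omega_X(U)$, for affine opens $U$.

Over $U$, choose a graded bundle of generators $\sG$ with a connection $\nabla$. Put $D_\nabla=\nabla+\delta$ and $\theta=\nabla y$. Then $\Omega_X(U)=\Omega_U\ten\Symm(\sG\oplus D_\nabla\sG)$, with $D_\nabla y=\theta+s$. Consider the finite filtration by degree in $\Omega_U$. The associated graded complex is the tensor product of $\Omega_U$, the Koszul complex of the locally regular sequence $\theta+s$ in $\sO(U)[\theta]$, and the symmetric algebra of a contractible complex.

By \eqref{finite}, completion is extension of scalars from $\sO(U)[\theta]$ to a ring $\cR$. For $\DR(X)$ and $\cA[\hbar^{1/2}]$ respectively, this ring is
\[
\cR=\sO(U)\llbracket\theta\rrbracket\qquad\text{and}\qquad \cR=\sO(U)[\hbar^{-1/2}\theta](\!(\hbar^{1/2})\!).
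\]
Both are flat over $\sO(U)[\theta]$. In either case the projection to $\Omega_U\ten\cR/(\theta+s)$ is therefore a quasi-isomorphism. In the first case the target is the de Rham complex of the formal completion $\hat U$ along $Z$, which computes $\H^*(Z\cap U,\Cx)$ by \cite{Har}.

In the second case there is no cohomology in negative degrees, so it suffices to determine the closed elements of $\cR/(\theta+s)$. Expand $f\in\cR$ as $\sum_k\hbar^kf_k$ with $f_k\in\sO(U)\llbracket\theta\rrbracket$. This sum converges in $\cR$. Ideals of $\cR$ are closed, because $\sO(U)[\hbar^{-1/2}\theta]\llbracket\hbar^{1/2}\rrbracket$ is Noetherian and complete. Hence $f$ lies in $(\theta+s)$ as soon as every $f_k$ does.

If $f$ is closed, then each $f_k$ gives a closed, hence locally constant, function on $\hat U$. The class of $f$ is therefore determined by the values $\ev_x(f)$. These are locally constant in $x$, and by the first case every locally constant function occurs.
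\end{proof}

\subsection{Twisted quantisations}\label{twistsn}

We return to the non-degenerate Poisson structure $\pi$. For a $1$-form $a$, the operator $[a,\iota_{\pi_j}]$ is contraction with a $(j-1)$-vector. It follows that $\cQ_\pi$ is a dg module over $\DR(X)\brh$.

\begin{lemma}\label{freelemma}
Let $\Psi\in\cQ_\pi$ have degree $e$, with leading term a volume form $\nu$. Then the maps
\[
\DR(X)\brh\to\cQ_\pi[e],\qquad\cA\to G_{\pi_2}[e]
\]
given by $a\mapsto a\Psi$ induce quasi-isomorphisms $\gr_w\to\gr_{w+v}$ for the weight filtrations.
\end{lemma}
\begin{proof}
After removing the factor $e^{\hbar\iota_{\pi_2}}$, the differential on each graded piece is $\delta$, and the map is $a\mapsto e^{-\hbar\iota_{\pi_2}}a\,e^{\hbar\iota_{\pi_2}}\nu$. Conjugation replaces a $1$-form $a$ with $a\pm\hbar\iota_{\pi_2^\sharp a}$. An $i$-form $a$ is therefore sent to
\[
\pm\hbar^i\iota_{\Symm^i(\pi_2^\sharp)(a)}\nu+(\text{terms of form degree}>v-i).
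\]
Filter the source by form degree $\le i$ and the target by form degree $\ge v-i$. The part of the target with $i<0$ is acyclic by Lemma \ref{berlemma}. For $i\ge0$, the map on graded pieces is a quasi-isomorphism by Lemma \ref{berlemma} and non-degeneracy. The values of $i\geq 0$ which occur are the same on both sides. They are those with $i\equiv w$ modulo $2$, subject for the first map to $i\le w$.
\end{proof}

In particular, if $D\Psi=\beta\Psi$ for a closed element $\beta\in\DR(X)\brh$ of positive weight, then both maps are filtered quasi-isomorphisms for the differential $D-\beta$ on the target.

\begin{proposition}\label{twistprop}
For every volume form $\nu$, there are a closed element $\beta\in F^1\DR(X)$ of degree $1$ and an element $\Psi\in\cQ_\pi$ with leading term $\nu$ such that $D\Psi=\beta\Psi$.
\end{proposition}
\begin{proof}
We first allow $\beta\in\DR(X)\brh$ of positive weight. Suppose that $D\beta$ has weights $\ge w$ and that $R:=(D-\beta)\Psi$ has weights $\ge v+w$. This holds for $w=1$ with $\beta=0$ and $\Psi=e^{\iota_{S_\pi}}\nu$.

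Since $(D-\beta)R=-(D\beta)\Psi$, the pair $(D\beta,R)$ defines a cocycle in the cone of the map $\gr_w\to\gr_{w+v}$ of Lemma \ref{freelemma}. That cone is acyclic. So there are $a$ of weight $w$ and $\Phi$ of weights $\geq v+w$ with $\delta a\equiv-D\beta$ and $R\equiv a\Psi+D\Phi$ modulo higher weights. Replacing $(\beta,\Psi)$ with $(\beta+a,\Psi-\Phi)$ increases $w$. In the limit, $D\beta=0$ and $D\Psi=\beta\Psi$.

Differentiating gives $(D-\beta)(\hbar\pd_\hbar\Psi)=(\hbar\pd_\hbar\beta)\Psi$ in $G_{\pi_2}$. By Lemma \ref{freelemma}, it follows that $\hbar\pd_\hbar\beta=Dc$ for some $c=\sum_k\hbar^kc_k\in\cA$. Thus $k\beta_k=Dc_k$. Multiplying $\Psi$ by $\exp(-\sum_{k\ge1}\hbar^kc_k/k)$ then replaces $\beta$ with $\beta_0$.
\end{proof}

\section{Square root Euler classes}\label{eulersn}

In this section we describe the Gaussian complex when the covariance is an orthogonal structure for which $s$ is isotropic, and compute the period of its generator.

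\begin{definition}
An isotropic datum $(W,E,s)$ consists of a smooth affine variety $W$, an oriented orthogonal bundle $(E,q)$ of rank $r$ on $W$, and a section $s$ with $q(s,s)=0$.
\end{definition}

Choose an orthogonal connection $\nabla$ on $E$, with curvature $R$. Regard $y$ as a section of $E\ten\sO_Y$, and put $\theta=\nabla y$. We have $D_\nabla y=\theta+s$ and $D_\nabla(\theta-s)=Ry-2\nabla s$. Since $s$ is isotropic, this gives
\begin{equation}\label{phase}
D\big(\half q(y,\theta-s)\big)=\half q(\theta,\theta)+\rho,\qquad \rho:=q(y,\nabla s)-\half q(y,Ry).
\end{equation}
The form $\rho$ is nilpotent.

\begin{definition}
In an \'etale-local oriented orthonormal frame, put $\pd_a=\pd/\pd\theta^a$, and define
\[
\Gamma:=\exp\Big(\frac{\hbar}{2}\sum_a\pd_a^2\Big)\frac{1}{\theta^1\cdots\theta^r},\qquad\Theta:=e^{-\rho/\hbar}\,\Gamma\ \in\ \Sigma_Y(W)\lah .
\]
\end{definition}

The local cohomology class $1/(\theta^1\cdots\theta^r)$ transforms by the inverse determinant under a change of frame, so $\Gamma$ and $\Theta$ are globally defined.

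\begin{lemma}\label{thetalemma}
Let $X$ be a dg manifold whose triple $(W,E,s)$ is an isotropic datum, and let $\bar b=q^{-1}$. Then $\Theta$ is closed, and $\alpha\mapsto\alpha\Theta$ is an isomorphism of complexes $\cA\to G_b$.
\end{lemma}
\begin{proof}
Conjugation by the exponential in $\Gamma$ gives
\[
e^{-\frac\hbar2\sum\pd_c^2}\,\theta^a\,e^{\frac\hbar2\sum\pd_c^2}=\theta^a-\hbar\pd_a .
\]
Since $\theta^a$ kills $1/(\theta^1\cdots\theta^r)$, it follows that $\hbar\pd_a\Gamma=-\theta^a\Gamma$. Hence
\[
D\Gamma=\sum_aD\theta^a\,\pd_a\Gamma=-\hbar^{-1}D\big(\half q(\theta,\theta)\big)\Gamma ,
\]
and \eqref{phase} gives $D\Theta=0$.

Choose a graded complement to $\sO_X\cdot\theta$ in $\Omega^1_X$ containing $\Omega^1_W$, and let $\Omega'$ be the $\sO_X$-algebra it generates. Then
\[
\Omega_X=\Omega'[\theta],\qquad \Sigma_X=\Omega'[\pd]\cdot(\theta^1\cdots\theta^r)^{-1}.
\]
By Lemma \ref{gausslemma}(1), we may assume $\iota_b=\half\sum\pd_a^2$. The map $\alpha\mapsto e^{-\hbar\iota_b}\alpha\Gamma$ is $\Omega'[\hbar^{\pm1}]$-linear and shifts weights by $-r$. It sends a monomial $\theta^K$ to $(-\hbar\pd)^K(\theta^1\cdots\theta^r)^{-1}$ plus terms with fewer derivatives. It is therefore bijective in each weight, so it gives an isomorphism $\cA\to\hat\Sigma$. Finally, $e^{-\rho/\hbar}$ is a unit of $\cA$.
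\end{proof}

For even $r$, Oh and Thomas \cite[\S3]{OT1} localise the Edidin--Graham class $\sqrt e(E)$ of \cite{EG} to a class $\sqrt e(E,s)$ supported on the zero scheme $Z$. We need the following facts (see also \cite[\S4]{KP} and \cite[\S1.1]{Par}).
\begin{itemize}
\item The class $\sqrt e(E,s)$ is bivariant. By \cite[Theorem 19.2]{Ful}, the cycle class of $\sqrt e(E,s)\cap[W]$ in $\H^r_Z(W,\Omega_W)$ thus commutes with arbitrary pullbacks of isotropic data.
\item Forgetting supports gives $\sqrt e(E)$, whose cohomology class is the Euler class of the real form of $E$. By Chern--Weil theory, this is $\zeta\,\Pf(R)$ in our normalisation.
\end{itemize}
For odd $r$, we set $\sqrt e(E,s)=0$.

\begin{proposition}\label{eulerprop}
For every isotropic datum,
\[
\per(\Theta)=\zeta\,\hbar^{-r/2}\,\sqrt e(E,s)\cap[W]\ \in\ \H^r_Z(W,\Omega_W)\lah .
\]
\end{proposition}
\begin{proof}
The class $\per(\Theta)$ commutes with pullback, by Properties \ref{perprops}. Interpolating between two connections over $W\times\bA^1$ then shows that it does not depend on $\nabla$.

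First suppose that $s=0$. By the Cartan formula, scaling $y$ acts trivially on the cohomology of $\Sigma_Y$. So $\Theta$ is cohomologous to its scale-invariant part. The term $\rho^k(\sum\pd_a^2)^l(\theta^1\cdots\theta^r)^{-1}$ scales with exponent $2k-2l-r$, and it vanishes for $2k>r$. The invariant part is therefore zero for odd $r$, and is $\pm\hbar^{-r/2}\Pf(R)\kappa$ for even $r$. Example \ref{basicex} gives the formula in this case, and fixes $\zeta$.

In general, let $\eta(W,E,s)$ be the difference of the two sides. Using the section $\lambda s$ over $W\times\bA^1$, the first case shows that $\eta$ always vanishes on forgetting supports. We may now assume that $W$ is connected and $s\ne0$.

Pullback is injective on cohomology with supports for proper birational maps of smooth varieties, and for affine bundles. By resolution of singularities and Jouanolou's device \cite{Jou}, we may therefore assume that the ideal of $Z$ is invertible. Then $s$ is a section of an isotropic line subbundle $\ell\subset E$. Since $W$ is affine, there is an orthogonal decomposition $E=(\ell\oplus\ell^*)\oplus E_0$.

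Let $J\to\mathbb{P}^r$ be an affine bundle with $J$ affine. Put $\ell'=\ell\boxtimes\sO(1)$ on $W\times J$, and let $W'$ be its total space. The tautological section of $\ell'\subset\ell'\oplus\ell'^*\oplus E_0$ is an isotropic datum on $W'$. The original datum is its pullback along the map $W\to W'$ given by $s$ and a point of $J$. On $W'$, forgetting supports is the map
\[
c_1(\ell)+c_1(\sO(1))\co\H^{r-2}(W\times\mathbb{P}^r,\Cx)\to\H^r(W\times\mathbb{P}^r,\Cx),
\]
which is injective. Hence $\eta$ vanishes on $W'$, and so on $W$.
\end{proof}

\section{Canonical quantisations}\label{canonsn}

We now reduce the general case to that of \S\ref{eulersn}, and deduce the main theorem.

\subsection{Self-dual models}\label{modelsn}

Fix an orientation $o$ of $X$. We recall the definition of the virtual class from \cite[\S4]{OT1}, in the form given in \cite[\S1]{Par}. Choose a self-dual resolution $B\to E'\to B^*$ of the tangent complex on $Z$, with $E'$ an oriented orthogonal bundle. The intrinsic normal cone of $Z$ pulls back to a cone $C\subset E'$, and $C$ is isotropic as a consequence of the Darboux theorem. With $\tau_C$ the tautological section of $E'$ on $C$, one sets
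\[
[X]^{\vir}_o:=\sqrt e(E',\tau_C)\cap[C].
\]
This operation on isotropic cones is independent of the resolution and commutes with flat pullback. For an isotropic datum $(W,E',s')$, applying it to the normal cone of the zero scheme gives $\sqrt e(E',s')\cap[W]$.

We will use dg manifolds $X'$ of the following form. Let $W_0\to V$ be an affine bundle with $W_0$ affine \cite{Jou}, and let $Z'\subset W_0$ be the preimage of $Z$. Let $P$ be a vector space with co-ordinates $x'$. Let $W$ be an affine \'etale neighbourhood of $Z'\times0$ in $W_0\times P$, and let $Q$ be a vector bundle on $W$. Write $p$ for all the projections to $V$, $Z$ and $X$, and cover $W$ by the affines $p^{-1}U_a$. Define
\[
\sO_{X'}:=p^*\sO_X[y',y'',z''],\qquad\delta y'=x',\quad\delta y''=0,\quad\delta z''=y'',
\]
where $y'\in P^*$ and $y''\in Q^*$ have degree $-1$, and $z''\in Q^*$ has degree $-2$. Thus $E'=E\oplus P\oplus Q$ and $s'=(s,x',0)$, with zero scheme $Z'$.

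Choose a connection on $Q$ and a splitting of $\Omega^1_{W_0}\to\Omega^1_{W_0/V}$. These give a decomposition of dg modules
\[
\Omega^1_{X'}=p^*\Omega^1_X\oplus\langle dx',dy',\nabla y'',\nabla z''\rangle\oplus(\sO_{X'}\ten\Omega^1_{W_0/V}).
\]
Extending $\pi_2$ by zero on the last two summands gives a cocycle $p^*\pi_2\in C(\sP^2_{X'})$. Call a bivector horizontal if it vanishes on the last summand. With $B=p^*T_V$, the restriction to $Z'$ of a global horizontal cocycle is a symmetric tensor on the complex
\[
T':=[\,B\oplus P\to E\oplus P\oplus Q\to F\oplus Q\,],
\]
which is a resolution of the pullback of \eqref{tangent}.

\begin{lemma}\label{modellemma}
We can choose $X'$, together with a horizontal $h\in C(\sP^2_{X'})$ of degree $-1$, so that $b:=p^*\pi_2+\delta h$ is a global section and the following hold.
\begin{enumerate}
\item $b^\sharp\co T'^*[-2]\to T'$ is an isomorphism of complexes on $Z'$.
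\item $\bar b=q^{-1}$ for an orthogonal structure $q$ making $(W,E',s')$ an isotropic datum, with orientation extending $o$.
\item $\sqrt e(E',s')\cap[W]=p^*[X]^{\vir}_o$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $W_0$ is affine, the pullback of $\pi_2$ to $W_0$ is cohomologous to a global horizontal cocycle. On $Z'$, this gives a quasi-isomorphism from $[F^*\to E^*\to B^*]$ to $[B\to E\to F]$. Write $\phi\co B^*\to F$ for its last component. Then $F$ is the sum of the images of $B^*$ and $E$.

Choose $P$ and a surjection $h_1\co P^*\ten\sO_{Z'}\to E$. Regard $h_1$ as a bivector of degree $-1$. Adding $\delta h_1$ extends $\phi$ to a map $(B\oplus P)^*\to F$, given on $P^*$ by $\pm h_1$ followed by $E\to F$. This map is surjective. Let $Q$ be its kernel, and choose a projection $h_2\co(B\oplus P)^*\to Q$, regarded as a bivector by placing $Q$ in degree $1$. Adding $\delta h_2$ turns $\phi$ into an isomorphism $(B\oplus P)^*\to F\oplus Q$.

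The resulting map $T'^*[-2]\to T'$ is a quasi-isomorphism, and by symmetry it is an isomorphism in degrees $0$ and $2$. It is therefore also an isomorphism in degree $1$. The bundle $Q$ extends to an affine \'etale neighbourhood $W$ of $Z'$, by \cite[Tag 07M5]{Sta}. Lifting $h_1$ and $h_2$ to horizontal bivectors on $X'$ gives (1).

After shrinking $W$, the covariance is invertible; let $q_1$ be its inverse. By (1), $T'$ is a self-dual resolution. The pullback of the intrinsic normal cone $[C_{Z/V}/T_V]$ to $E'|_{Z'}$ is
\[
p^*C_{Z/V}\times P=C_{Z'/W}.
\]
This cone is isotropic, which says that $q_1(s',s')$ lies in $I'^3$, for $I'$ the ideal of $Z'$. Write $q_1(s',s')=c(s',s',s')$ with $c$ a symmetric trilinear form, and put $q:=q_1-c(s',-,-)$. Then $q(s',s')=0$.

After shrinking $W$ again, $q$ is non-degenerate and $q^{-1}-q_1^{-1}\in I'\cdot\Symm^2E'$. So there are sections $y_i$ of $E'^*$ and horizontal bivectors $\xi_i$ of degree $0$ with $q^{-1}-q_1^{-1}=\sum_i\delta(y_i)\bar\xi_i$. Adding $\delta(\sum_iy_i\xi_i)$ changes the covariance to $q^{-1}$, and does not change the restriction to $Z'$. The orientation of $E'|_{Z'}$ given by $o$ extends after passing to a further affine \'etale neighbourhood. This gives (2), and (3) follows from the description of the cone above.
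\end{proof}

Let $n'$ and $r'$ be the ranks of $B\oplus P$ and $E'$, so that $v=2n'-r'$. We also write $p^*$ for the pullback isomorphism from the Borel--Moore homology of $Z$ to that of the affine bundle $Z'$.

\begin{proposition}\label{transferprop}
Let $\beta\in F^1\DR(X)$ be closed of degree $1$. Let $\Psi\in\cQ_\pi$ have degree $e$ and satisfy $D\Psi=\beta\Psi$, with leading term a volume form $\nu$. Then there is an element $\alpha\in\cA(X')$ of degree $0$ such that
\begin{enumerate}
\item $D\alpha=\beta\alpha$;
\item for every closed point $x\in Z'$,
\[
\ev_x(\alpha)\in\zeta\,\hbar^{n'}\,(\nu/o)(x)\,(1+\hbar\Cx\brh);
\]
\item if $\beta=0$, then $\per(\alpha\Theta)=\pm p^*\per(\Psi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
As in Example \ref{basicex}, take the closed integral forms
\[
\tau=\prod dx'/dy',\qquad \kappa=\prod y''/dy''=\prod y''/\nabla y''.
\]
Multiplication by them commutes with $\iota_{p^*\pi_2}$, so $p^*\Psi\cdot\tau\kappa$ lies in $G_{p^*\pi_2}(X')$. By Lemmas \ref{gausslemma} and \ref{thetalemma}, we can write
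\[
U_h(p^*\Psi\cdot\tau\kappa)=\alpha\Theta
\]
for a unique $\alpha\in\cA(X')$, and $\alpha$ satisfies (1). Since $U_h$ is homotopic to the identity, (3) follows from Properties \ref{perprops} and Example \ref{basicex}.

For (2), restrict to an affine neighbourhood of $x$ which lies in one member of the cover and on which $Q$ is trivial. For each basis vector of $Q$, we have
\[
D(z''/dy'')=dz''/dy''+y''/dy''.
\]
So $\kappa$ differs by a coboundary from $\kappa':=\pm\prod dz''/dy''$. Replacing $\kappa$ with $\kappa'$ changes $p^*\Psi\cdot\tau\kappa$ by a $(D-\beta)$-coboundary in $G_{p^*\pi_2}$; by Lemma \ref{gausslemma}(1), that complex can be computed using the trivial connection on $Q$. The replacement therefore does not change $\ev_x(\alpha)$.

Now $\tau\kappa'$ has weight $0$. Pass to the fibre at $x$, where the generators of $\sO_{X'}$ vanish but their differentials do not. There $\nabla y''=dy''$ and $\nabla z''=dz''$. By Lemma \ref{gausslemma}(3), $\alpha\Theta$ has weights $\geq v$ on this fibre, and its component of weight $v$ is
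\[
e^{\hbar\iota_b}\nu',\qquad\nu':=p^*\nu\cdot\tau\kappa'.
\]
An element of the fibre of $\Sigma_X$ of degree $n-m$ and form degree $n+m-r$ must be a combination of terms $\prod dx\cdot dz^{i_1}\cdots dz^{i_m}/\prod dy$. Thus $\nu'$ is a top form on $B\oplus P$, times a form of degree $n'$ in $dz,dz''$, times $1/(\theta^1\cdots\theta^{r'})$.

Next set all differentials other than $\theta$ to zero. This sends $\Theta$ to $\Gamma$, and sends $\alpha$ to a series $\alpha_x$ in $\theta$ and $\hbar^{\pm1}$. At $x$ we have $\iota_b=\half\sum\pd_a^2+\iota_\phi$, where $\phi$ is the perfect pairing between the outer terms of $T'$. Only the $n'$th power of $\iota_\phi$ contributes, so $e^{\hbar\iota_b}\nu'$ is sent to
\[
e^{\frac\hbar2\sum\pd_a^2}\,\frac{(\hbar\iota_\phi)^{n'}}{n'!}\,\nu'=\zeta\,\hbar^{n'}(\nu/o)(x)\,\Gamma .
\]
Here we have used that contraction with $\det\phi$ is the identification of $\det\bL_X$ with $\det E'$ through which $o$ orients $E'$. Multiplication by $\Gamma$ is injective and shifts weights by $-r'$. Hence $\alpha_x$ is $\zeta\hbar^{n'}(\nu/o)(x)$ plus terms of higher weight. Setting $\theta=0$ gives (2).
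\end{proof}

\begin{corollary}\label{percor}
Let $\Psi$ be a quantisation with leading term $\nu$. Then $\nu/o$ is locally constant on the closed points of $Z$, and
\[
\per(\Psi)=\zeta\,\hbar^{v/2}\,u\,[X]^{\vir}_o
\]
for some $u\in\H^0(Z,\Cx)\brh$ with constant term $\nu/o$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{transferprop} with $\beta=0$. By Lemma \ref{drlemma}, $\alpha$ is cohomologous to the locally constant function $x\mapsto\ev_x(\alpha)$, which has the form $\zeta\hbar^{n'}u$. Proposition \ref{eulerprop} and Lemma \ref{modellemma} then give
\[
p^*\per(\Psi)=\zeta\hbar^{n'}u\,\per(\Theta)=\zeta\hbar^{n'-r'/2}u\,p^*[X]^{\vir}_o .\qedhere
\]
\end{proof}

\subsection{Virtual fundamental classes}

\begin{definition}
A quantisation $\Psi$ lifts an orientation $o$ if its leading term equals $o$ at every closed point of $Z$. It is homogeneous if $\hbar\pd_\hbar\Psi$ is cohomologous in $G_{\pi_2}$ to $c\Psi$ for some $c\in\H^0(Z,\Cx)$.
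\end{definition}

Homogeneity is the counterpart of the condition in \cite{Pri2} that the de Rham power series compatible with a quantisation should have no higher terms.

\begin{theorem}\label{mainthm}
Let $X$ be a quasi-projective $(-2)$-shifted symplectic derived scheme of virtual dimension $v$, with underlying scheme $Z$.
\begin{enumerate}
\item $X$ admits a quantisation if and only if it is orientable.
\item Each orientation $o$ lifts to a homogeneous quantisation $\Psi_o$, unique up to homotopy. Multiplication by $\Psi_o$ is an isomorphism
\[
\H^*(Z,\Cx)\brh\to\H^{*+e}(\cQ_\pi),
\]
under which homotopy classes of quantisations correspond to units of $\H^0(Z,\Cx)\brh$.
\item For all $\gamma\in\H^*(Z,\Cx)$,
\[
\per(\gamma\Psi_o)=\zeta\,\hbar^{v/2}\,\gamma\cap[X]^{\vir}_o\ \in\ \H^{BM}_*(Z,\Cx)\brh .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that $\Psi$ is a quantisation, with leading term $\nu$. Quantisations pull back along \'etale maps to $V$, and orientations $o$ exist \'etale locally. By Corollary \ref{percor}, the function $(\nu/o)^2$ is constant on each connected component of $Z$. A constant multiple of $\nu$ on each component thus splits the orientation torsor.

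Conversely, let $o$ be an orientation, and extend it to a volume form. Proposition \ref{twistprop} gives $\Psi$ with $D\Psi=\beta\Psi$, where $\beta\in F^1\DR(X)$ does not involve $\hbar$. Take $\alpha$ as in Proposition \ref{transferprop}. Its coefficient $\alpha_{n'}$ of $\hbar^{n'}$ is a cocycle in $(\DR(X'),D-\beta)$ which vanishes at no point of $Z'$.

We claim that $(\DR(X),D-\beta)\to(\DR(X'),D-\beta)$ is a quasi-isomorphism. Factor it through $X_0:=X\times_VW_0$. The map $X'\to X_0$ is a weak equivalence of dg manifolds, so it induces a quasi-isomorphism on each Hodge graded piece. For $X_0\to X$, filter by form degree along $X$. The graded pieces are $\Omega^i_X\ten_{\sO_V}p_*\Omega^\bullet_{W_0/V}$, and these are quasi-isomorphic to $\Omega^i_X$ because $W_0\to V$ is an affine bundle. In both cases $\beta$ acts trivially on the graded pieces, which proves the claim.

Hence there is an element $a\in\DR(X)$ of degree $0$ with $Da=\beta a$ which vanishes at no point of $Z$. Multiplication by $a$ is a filtered quasi-isomorphism from $(\DR(X),D+\beta)$ to $(\DR(X),D)$. So there is also an element $a'$ with $Da'=-\beta a'$ and with $aa'$ cohomologous to $1$. Then $a'\Psi$ is a quantisation.

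(2) Let $\Psi$ be a quantisation. By Lemmas \ref{freelemma} and \ref{drlemma}, multiplication by $\Psi$ gives isomorphisms
\[
\H^*(Z,\Cx)\brh\cong\H^{*+e}(\cQ_\pi),\qquad\H^0(Z,\Cx)\lah\cong\H^e(G_{\pi_2}).
\]
Moreover, $u\Psi$ is a quantisation exactly when $u$ is a unit. By Corollary \ref{percor}, we can rescale $\Psi$ by a locally constant function so that it lifts $o$.

The cocycle $\hbar\pd_\hbar\Psi$ has weights $\ge v$. Since the quasi-isomorphism of Lemma \ref{freelemma} is filtered, this cocycle is cohomologous to $c\Psi$ for some $c=\sum_{k\ge0}c_k\hbar^k\in\H^0(Z,\Cx)\brh$. Replacing $\Psi$ with $u\Psi$ adds $\hbar\pd_\hbar\log u$ to $c$. There is exactly one $u\equiv1$ modulo $\hbar$ which makes $c$ independent of $\hbar$, namely $u=\exp(-\sum_{k\ge1}c_k\hbar^k/k)$. This defines $\Psi_o$.

(3) By Corollary \ref{percor}, we have $\per(\Psi_o)=\zeta\hbar^{v/2}u[X]^{\vir}_o$ with $u\equiv1$ modulo $\hbar$. The period map commutes with $\hbar\pd_\hbar$. On each connected component of $Z$, the series $\per(\Psi_o)$ is therefore an eigenvector of $\hbar\pd_\hbar$, and so involves at most one power of $\hbar$. Hence $u[X]^{\vir}_o=[X]^{\vir}_o$. This is the case $\gamma=1$, and the general case follows from Properties \ref{perprops}(3).
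\end{proof}

\begin{remark}
When $Z$ is projective, write $\int$ for the degree of the component of $\per$ in $\H_0(Z,\Cx)$. Theorem \ref{mainthm} then reads
\[
\int\gamma\,\Psi_o=\zeta\,\hbar^{v/2}\int_{[X]^{\vir}_o}\gamma .
\]
For moduli of stable sheaves on a Calabi--Yau fourfold, the integrals on the right are the Donaldson--Thomas invariants with arbitrary insertions. They occur in the quantisation at order $\hbar^{v/2}$, and the period of every other coefficient of $\Psi_o$ vanishes.
\end{remark}

\end{document}
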